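\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\Nm}{{\rm N}}

\title{The Bump--Hoffstein conjecture on metaplectic theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

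\begin{abstract}
Let $F$ be a number field containing the $2n$-th roots of unity. We prove the conjecture of Bump and Hoffstein that, on $n$-fold metaplectic covers over $F$, the Rankin--Selberg convolution of an automorphic form on $\GL_k$ with a theta function on $\GL_a$ is a Whittaker coefficient of the Eisenstein series induced from that form and a theta function on $\GL_{n-a}$. The result holds for all $k$ and all $a<n$. In general neither side is an Euler product.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $F$ be a number field containing the group $\mu_{2n}$ of $2n$-th roots of unity. For odd $n$ this only asks that $\mu_n\subset F$. Kazhdan and Patterson \cite{KP} constructed theta functions on the $n$-fold covers of $\GL_a$. When $a=n-1$ or $n$, their Whittaker coefficients can be computed from local uniqueness. When $2\le a\le n-2$, uniqueness fails and no general formula is known. Bump and Hoffstein \cite{BH} predicted that these coefficients nevertheless satisfy the following identities.

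\begin{conjecture}[Bump--Hoffstein]\label{conj}
Let $f$ be an automorphic form on the $n$-fold cover of $\GL_k$, and let $a\le n$. The Rankin--Selberg convolution of $f$ with the complex conjugate of a theta function on $\GL_a$ is a Whittaker coefficient of the normalized Eisenstein series on $\GL_{k+n-a}$ induced from $f$ and a theta function on $\GL_{n-a}$.
\end{conjecture}

For $a=n$ the conjecture says that the convolution is an Euler product, and this is a local statement. Bump and Friedberg \cite{BF} reduced it to an identity for a generating function, which was proved in \cite{Gi}.

\begin{theorem}[Ginzburg]\label{ginzburg}
For $k<n$, the unramified Rankin--Selberg integral of a representation $\pi$ of the $n$-fold cover of $\GL_k$ against the theta representation of the cover of $\GL_n$ is $L(ns-\frac{n-1}2,\pi)$ times the value at $1$ of the Whittaker function of $\pi$.
\end{theorem}

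Gao \cite{Gao3} considered the Eulerian case for other covers. The general conjecture was studied in depth by Suzuki \cite{Su1,Su2}, whose work is the closest to ours. In particular, he obtained information on the arguments of the coefficients of the quartic theta function; see also \cite[\S1]{FG2}. For $2\le a\le n-2$ the conjecture is not a local statement, because it relates two systems of coefficients which local theory does not determine. To our knowledge it has remained open over number fields for general $n$ and $a$. We prove it here for all $n$, $a$ and $k$. To state the result we must fix the covers and say how the bad places are treated.

Let $\A$ be the ring of adeles of $F$. Let $G_r(\A)$ be the inverse image of the Siegel Levi subgroup $\GL_r(\A)$ in Matsumoto's extension of $\Sp_{2r}(\A)$ by $\mu_{2n}$, and define $G_r(F_v)$ in the same way. Over $\SL_r$ this extension comes from the usual $n$-fold cover; see Section \ref{remark}. These covers are due to Savin and are described in \cite{Ka}. They have the following properties.
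\begin{itemize}
\item They split, in compatible ways, over $\GL_r(F)$, over unipotent subgroups, at the archimedean places, and over $K_v=\GL_r(\OO_v)$ for $v\nmid2n$.
\item Disjoint diagonal blocks commute. A block of size $j$ is a copy of $G_j$, and permutation matrices permute these copies.
\item The commutator of $G_1(F_v)$ is the Hilbert symbol of order $n$.
\end{itemize}
We fix an embedding $\mu_{2n}\subset\C^\times$, and \emph{genuine} refers to it. Write $N_r$ for the upper unipotent subgroup, $\delta_r$ for the modulus character of the Borel subgroup, and $U_{r,r'}$ for the unipotent radical of the standard parabolic subgroup of type $(r,r')$. Put $\nu=|\det|$ and $[H]=H(F)\backslash H(\A)$. A fixed non-trivial character $\psi$ of $F\backslash\A$ gives the usual character of $N_r(\A)$, and $W_\varphi$ denotes the Whittaker coefficient of $\varphi$. We embed $\R_{>0}$ at the archimedean places so that $|r|_\A=r$.

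Fix a genuine unitary character $\chi$ of the inverse image of $\A^{\times n}$ in $G_1(\A)$, trivial on $F^{\times n}$ and on $\R_{>0}$. Let $\Theta_1$ be the space of smooth functions on $F^\times\backslash G_1(\A)$ which transform by $\chi$. The theta representation $\Theta_r$ of $G_r(\A)$ is generated by the residues at $s_i=(r+1-2i)/2n$ of the Eisenstein series induced from $\Theta_1\nu^{s_1}\otimes\dots\otimes\Theta_1\nu^{s_r}$. We work with its space of smooth vectors.

Let $S$ be a finite set of places containing the archimedean ones, those dividing $2n$, and those where $\chi$ or $\psi$ is ramified. Let $\A^S$ be the adeles outside $S$, and let $K^S=\prod_{v\notin S}K_v$. For $v\notin S$, all measures give volume $1$ to the integral points. Let $q_v$ be the order of the residue field, fix a lift $\varpi_v\in G_1(F_v)$ of a uniformizer, and put $\varpi_v^\mu=\diag(\varpi_v^{\mu_1},\dots,\varpi_v^{\mu_r})$ for $\mu\in\Z^r$. Let $z_i$ be the operator $\chi(\varpi_v^n)^{-1}\varpi_v^{ne_i}$ on normalized Jacquet modules along $N_r$. The Satake isomorphism \cite{Mc} identifies the spherical Hecke algebra with the symmetric Laurent polynomials in the $z_i$. An unramified representation $\pi_v$ thus has Satake parameters $x_i$, and $L(s,\pi_v)=\prod_i(1-x_iq_v^{-s})^{-1}$.

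We use the following standard facts. See \cite[\S\S I.2, II.1]{KP}, and \cite{Gao1,Gao2,Ka} for the present covers.
\begin{enumerate}
\item[($\Theta$1)] $\Theta_r=\otimes_v\Theta_{r,v}$ is irreducible and square-integrable modulo $\R_{>0}$. Each $\Theta_{r,v}$ is a quotient of a principal series representation, and is unramified for $v\notin S$.
\item[($\Theta$2)] For $\Phi\in\Theta_{r+r'}$, the constant term $\Phi_{U_{r,r'}}$, restricted to $G_r(\A)\times G_{r'}(\A)$, lies in the completed tensor product
\[
\Theta_r\nu^{\frac{r'}2(1-\frac1n)}\,\widehat\otimes\,\Theta_{r'}\nu^{-\frac r2(1-\frac1n)}.
\]
It is non-zero for some $\Phi$.
\item[($\Theta$3)] For $v\notin S$, the operator $z_i$ acts on the normalized Jacquet module of $\Theta_{r,v}$ by $q_v^{(r+1)/2-i}$.
\end{enumerate}

\begin{definition}
Let $\WW_r$ be the space of restrictions to $G_r(\A^S)$ of the functions $W_\varphi$ with $\varphi\in\Theta_r^{K^S}$.
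\end{definition}

An element of $\WW_r$ is the system of Whittaker coefficients of a theta function of level $S$. The space $\WW_r$ is finite dimensional. Indeed, for $g\in G_r(\A^S)$ the map $\varphi\mapsto W_\varphi(g)$ is a continuous Whittaker functional on the irreducible representation $\Theta_r^{K^S}$ of $G_r(F_S)$, and such functionals form a finite dimensional space by ($\Theta$1).

Let $\pi$ be an irreducible genuine unramified representation of $G_k(\A^S)$. A \emph{spherical Whittaker function} of $\pi$ is a function $W(g)=\lambda(g\varphi)$, where $\varphi$ is the spherical vector and $\lambda$ is any Whittaker functional. Let $\mu=(\mu_v)_{v\notin S}$ be a family of partitions, almost all empty. Put $\dd(\mu)=\prod_v\mathfrak p_v^{|\mu_v|}$ and
\[
W^\natural(\mu)=\delta_k^{-1/2}(\varpi^\mu)\,W(\varpi^\mu).
\]
We set $W^\natural(\mu)=0$ if some $\mu_v$ has more than $k$ parts. For $W'\in\WW_a$, the Rankin--Selberg convolution is
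\[
R(s;W,W')=\sum_\mu W^\natural(\mu)\,\overline{W'^{\natural}(\mu)}\;\Nm\dd(\mu)^{-s}.
\]
For $W''\in\WW_b$, define a function on $G_{k+b}(\A^S)$ by
\[
f_s(u\,\diag(g,h)\kappa)=|\det g|^{s+b/2}|\det h|^{-k/2}\,W(g)W''(h),
\]
where $u\in U_{k,b}(\A^S)$ and $\kappa\in K^S$. Put
\[
J(s;W,W'')=\int_{U_{b,k}(\A^S)}f_s(\omega_k u)\,\overline{\psi(u)}\,du,
\qquad \omega_k=\begin{pmatrix}0&1_k\\1_b&0\end{pmatrix}.
\]
The elements $u$ for which $\det g$, in the Iwasawa decomposition of $\omega_ku$, generates a given ideal $\dd$ form a compact set, which is empty unless $\dd$ is integral. So $R$ and $J$ are formal Dirichlet series indexed by the integral ideals prime to $S$. Identities between such series are meant ideal by ideal.

Suppose that $W$ comes from a cusp form. Then both series converge for $\re s\gg0$. The Rankin--Selberg integrals of $\pi\times\overline{\Theta}_a$ are finite sums of series $R$ multiplied by integrals over $F_S$. In the same way, the Whittaker coefficients of the Eisenstein series induced from $\pi\nu^s\otimes\Theta_b$ are finite sums of series $J$. The normalizing factor of this Eisenstein series is $L^S(ns+\frac{b+1}2,\pi)$. Our main result is the following; Part (B) is Conjecture \ref{conj} for $a<n$.

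\begin{theorem}\label{main}
Let $n=a+b$ with $a,b\ge1$. Let $W$ range over the spherical Whittaker functions of all irreducible genuine unramified representations $\pi$ of $G_k(\A^S)$, for all $k\ge1$.
\begin{enumerate}
\item[(A)] For $W'\in\WW_n$,
\[
R(s+\tfrac12;W,W')=L^S(ns+\tfrac12,\pi)\,W(1)\overline{W'(1)}.
\]
\item[(B)] There is a unique conjugate-linear bijection $\WW_b\to\WW_a$, $W''\mapsto W'$, such that for all $k$, $\pi$ and $W$,
\[
R(s+\tfrac12;W,W')=L^S(ns+\tfrac{b+1}2,\pi)\,J(s;W,W'').
\]
\item[(C)] Let $W''\mapsto W'$ be as in (B). Let $d=\prod_{v\mid\dd}\varpi_v$ for a squarefree ideal $\dd$ prime to $S$. Then
\[
\overline{(\delta_a^{-1/2}W')(\diag(d,1_{a-1}))}
=g(d)\,(\delta_b^{-1/2}W'')(\diag(1_{b-1},d^{-1})).
\]
Here $g(d)=\prod_{v\mid\dd}g_v$, and $q_v^{1/2}g_v$ is a root of unity times a Gauss sum of a character of order $n$ of the residue field. The number $g_v$ does not depend on $W''$.
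\end{enumerate}
\end{theorem}

For $k<n$, Part (A) is Theorem \ref{ginzburg}. We include a short proof because we need it for all $k$. The new result is the global Part (B); the unramified computations leading to it are related to those of \cite{Su1,Su2}. For $n=3$ and $a=2$, Part (C) recovers the appearance of Gauss sums in the cubic theta function \cite{Pa}. For $n=4$ and $a=2$ it is a relation of the kind found by Suzuki. In general, it expresses coefficients on $\GL_a$ through coefficients on $\GL_{n-a}$.

The plan of the proof has a parallel in Patel's work \cite{Pat} on a branching problem for the double cover of $\GL_2$, where Whittaker functionals are also not unique. Patel keeps the whole finite dimensional Whittaker module as a multiplicity space. He then joins the given representation to a complementary one, so that the pair can be compared with a representation for which the answer is known. In our problem the complement of $\Theta_a$ is $\Theta_b$. The two together form a constant term of $\Theta_n$, and for $\Theta_n$ the answer is Part (A).

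In Section \ref{pole} we recover this constant term as the residue of a Rankin--Selberg integral for $\Theta_b\times\overline\Theta_n$. As in \cite{Pat}, the Whittaker part of the Kirillov model is separated from the Jacquet modules by comparing exponents. In Section \ref{partB} we apply Part (A) to the representation induced from $\pi\nu^s\otimes\Theta_b$, unfold along the open orbit, and take that residue. A count of dimensions then replaces all computations at the places in $S$.

\section{Part A of Theorem \ref{main}}\label{partA}

In this section we fix $v\notin S$ and drop it from the notation.

\subsection{Whittaker functions and the Jacquet module}
Let $\pi$ be an admissible genuine representation of $G_m$. Let $\lambda$ be a Whittaker functional on $\pi$, let $\varphi$ be a $K$-fixed Hecke eigenvector, and put $W(g)=\lambda(g\varphi)$.

Let $I_1\subset K$ be the upper triangular pro-$p$ Iwahori subgroup, and let $T_1$ be its diagonal part. The natural map $\xi\mapsto\bar\xi$ is a bijection $\pi^{I_1}\to(\pi_{N_m})^{T_1}$. Surjectivity is Jacquet's lemma. Injectivity holds because the operators attached to double cosets of $I_1$ are invertible; see \cite{GGK} for covers. Define a functional $\lambda^\sharp$ on $(\pi_{N_m})^{T_1}$ by $\lambda^\sharp(\bar\xi)=\lambda(\xi)$ for $\xi\in\pi^{I_1}$.

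Put $o=(-1,-2,\dots,-m)$, and define a function on all of $\Z^m$ by
\[
A(o+\mu)=\delta_m^{-1/2}(\varpi^\mu)\,\lambda^\sharp(\varpi^\mu\bar\varphi).
\]
If $\mu_1\ge\dots\ge\mu_m$, the average of $\varpi^\mu\varphi$ over $N_m(\OO)$ is fixed by $I_1$. So in that case $A(o+\mu)=\delta_m^{-1/2}(\varpi^\mu)W(\varpi^\mu)$. We let $z_i$ act on functions on $\Z^m$ by
\[
(z_iA)(l)=\chi(\varpi^n)^{-1}A(l+ne_i).
\]
A symmetric polynomial in the $z_i$ acts on $A$ by its value at the Satake parameters of $\varphi$.

The next lemma gives the simplest relations of the $q$-wedge space of \cite{KMS}. The link between that space and metaplectic Whittaker functions is due to \cite{BBBG}.

\begin{lemma}\label{swap}
Let $l\in\Z^m$ and $d=l_i-l_{i+1}$. Let $l'$ be obtained from $l$ by interchanging $l_i$ and $l_{i+1}$.
\begin{enumerate}
\item If $d=0$, then $A(l)=0$.
\item If $0<d<n$, then $A(l')=\gamma A(l)$ with $|\gamma|^2=q^{-1}$. The constant $\gamma$ depends only on $i,l_i,l_{i+1}$, and not on $m,\pi,\lambda,\varphi$.
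\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\le d<n$, and put $t=\varpi^{l-o}$ and $t'=\varpi^{l'-o}$. Let $x(\cdot)$ and $x_-(\cdot)$ be the root subgroups in positions $(i,i+1)$ and $(i+1,i)$. Let $MU$ be the standard parabolic subgroup whose Levi subgroup $M$ is generated by them and the torus. The vector $t'\varphi$ is fixed by $x(\mathfrak p^{-d-1})$ and by $x_-(\mathfrak p^{d+1})$. So the average $\xi$ of $x_-(c)t'\varphi$ over $c\in\mathfrak p$ is fixed by $I_1\cap M$.

For $1\le e\le d$, the Iwasawa decomposition in the block $G_2$ gives
\[
x_-(\varpi^e)t'\in x(\varpi^{-e})\,t_eK.
\]
Here $t_e$ is, up to $\mu_{2n}$, the element $\varpi^{l'-o+(d+1-e)(e_i-e_{i+1})}$. In particular $t_1\in\mu_{2n}t$. Now apply the diagonal matrix with a unit $u$ in position $i$. We obtain
\[
x_-(\varpi^e/u)\,t'\varphi=\eta(u)^{d+1-e}\,x(u\varpi^{-e})\,t_e\varphi,
\]
where $\eta$ is the character of order $n$ of $\OO^\times/(1+\mathfrak p)$ given by the commutator with $\varpi$. Hence, with $du$ the additive measure,
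\[
\xi=q^{-d}t'\varphi+\sum_{e=1}^dq^{1-e}\int_{\OO^\times}\eta(u)^{d+1-e}x(u\varpi^{-e})\,t_e\varphi\,du.
\]
All the characters $\eta^{d+1-e}$ are non-trivial, so $\bar\xi=q^{-d}t'\bar\varphi$.

Choose $\zeta\in\varpi^{n\Z^m}$ which is central in $M$ and strictly contracts $U$. For large $r$, the average of $\zeta^r\xi$ over $U(\OO)$ is fixed by $I_1$. Therefore $\lambda^\sharp(\zeta^r\bar\xi)=\lambda(\zeta^r\xi)$. In $\lambda(\zeta^r\xi)$ the first term vanishes, since $t'\varphi$ is fixed by $x(\mathfrak p^{-1})$. The terms with $e\ge2$ also vanish, since $\eta$ is trivial on $1+\mathfrak p$. Thus, for large $r$,
\[
q^{-d}\lambda^\sharp(\zeta^rt'\bar\varphi)=
\begin{cases}0,&d=0,\\ q^{-1}\mathfrak g\,\lambda^\sharp(\zeta^rt_1\bar\varphi),&d>0,\end{cases}
\]
where $\mathfrak g$ is a Gauss sum of $\eta^d$. As $\zeta$ acts invertibly on the finite dimensional space $(\pi_{N_m})^{T_1}$, the same holds for $r=0$. It remains to note that $\delta_m^{1/2}(t')=q^d\delta_m^{1/2}(t)$ and $|\mathfrak g|^2=q$.
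\end{proof}

Take $\pi=\Theta_n$, and write $B$ for the corresponding function on $\Z^n$. By ($\Theta$3),
\begin{equation}\label{period}
z_iB=q^{(n+1)/2-i}B.
\end{equation}
Using \eqref{period} we can move all entries of $l$ into $[-n,-1]$, and by Lemma \ref{swap} we can then sort them. It follows that $B(l)=0$ unless the $l_i$ are distinct modulo $n$, and that $B$ is determined by $B(o)$.

So $\Theta_n$ has at most one spherical Whittaker function up to scalars. It is known to have a non-zero one. This also follows from Corollary \ref{generic}, whose proof does not use the present section. We let $W_n$ be the one with $W_n(1)=1$, and normalize $B$ accordingly.

\subsection{Completion of the proof of Part A}
The following identity is closely related to the Pieri rule for ribbon tableaux \cite{LLT}.

\begin{proposition}\label{euler}
For every $m$, and for $\pi,\lambda,\varphi$ as above,
\[
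R(s;W,W_n)=L(ns-\tfrac{n-1}2,\pi)\,W(1).
\]
\end{proposition}

\begin{proof}
Put $X=q^{-s}$ and $Y=q^{(n-1)/2}X^n$. For $0\le j\le m$ let
\[
A_j=\prod_{i=j+1}^m(1-Yz_i)\,A.
\]
Then $A_m=A$ and $A_0=L(ns-\frac{n-1}2,\pi)^{-1}A$, and
\begin{equation}\label{step}
A_j=A_{j-1}+Yz_jA_j.
\end{equation}
The function $A_j$ satisfies the relations of Lemma \ref{swap} for $i<j$, with the same constants.

Let $p=\min(m,n)$. If $j>n$, the $j$-th entry of $o+ne_j$ equals its $(j-n)$-th entry, and exceeds the entries between them by $1,\dots,n-1$. Lemma \ref{swap} then gives $(z_jA_j)(o)=0$. Hence $A_p(o)=A(o)=W(1)$.

We regard $l\in\Z^p$ as an element of $\Z^m$ or $\Z^n$ by setting $l_i=-i$ for $i>p$. Put
\[
P_j(l)=A_j(l)\,\overline{B(l)}\,X^{\sum_i(l_i+i)}.
\]
Suppose that $1\le j\le p$ and $l_1>\dots>l_j>l_1-n$. Let
\[
l^+=(l_j+n,l_1,\dots,l_{j-1},l_{j+1},\dots,l_p),
\]
which satisfies the same inequalities. Applying Lemma \ref{swap} $j-1$ times, we get
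\[
A_j(l+ne_j)=\gamma A_j(l^+),\qquad B(l+ne_j)=\gamma B(l^+),
\]
with the same $\gamma$, and $|\gamma|^2=q^{1-j}$. By \eqref{period},
\[
(z_jA_j)(l)\,\overline{B(l)}
=q^{j-\frac{n+1}2}A_j(l+ne_j)\,\overline{B(l+ne_j)}
=q^{-\frac{n-1}2}A_j(l^+)\,\overline{B(l^+)}.
\]
So \eqref{step} becomes
\[
P_j(l)=P_{j-1}(l)+P_j(l^+).
\]

We iterate this identity in $\C[[X]]$, starting from $P_p(o)$. At each step the smallest of the first $j$ entries is either fixed for good or raised by $n$. Consider the sequences $l_1>\dots>l_p\ge-p$ whose entries are congruent modulo $n$ to $-1,\dots,-p$ in some order. Each of them is reached by exactly one series of choices, and no other sequence is reached. For all other $l_1>\dots>l_p\ge-p$ we have $B(l)=0$. Therefore
\[
W(1)=P_p(o)=\sum_{l_1>\dots>l_p\ge-p}P_0(l)
=L(ns-\tfrac{n-1}2,\pi)^{-1}R(s;W,W_n).\qedhere
\]
\end{proof}

The local spaces of Whittaker functionals are finite dimensional. So a spherical Whittaker function on $G_k(\A^S)$, restricted to finitely many places, is a finite sum of products of local ones. Part (A) follows.

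\section{The pole of a Rankin--Selberg integral}\label{pole}

In this section $G_b$ is the upper left block of $G_n$, and $G_a$ is the lower right block. For a matrix $y$ with $b$ columns put
\[
\bar u(y)=\begin{pmatrix}1_b&0\\y&1\end{pmatrix}.
\]
Let $M'\subset M_{a\times b}$ consist of the matrices with last row zero. For $\Phi\in\Theta_n$, $\theta\in\Theta_b$ and $h\in G_b(\A)$ define
\begin{align}
\KK(\Phi)(h)&=|\det h|^{-a/2}\int_{M'(\A)}W_\Phi(h\bar u(y))\,dy,\label{kernel}\\
Z(w;\theta,\Phi)&=\int_{N_b(\A)\backslash\GL_b(\A)}W_\theta(h)\,\overline{\KK(\Phi)(h)}\,|\det h|^w\,dh.\notag
\end{align}
This is one of the integrals of \cite{JPSS}. The double integral converges absolutely for $\re w\gg0$ by the usual gauge estimates \cite{JPSS,Co}, which use only smoothness and uniform moderate growth.

Put $w_0=1-\frac a{2n}=\frac12+\frac b{2n}$, and
\[
E^0_\Phi(h)=|\det h|^{a/2-1}\int_{[N_a]}\Phi_{U_{a,b}}(\diag(u,h)\,\omega_a)\,\overline{\psi(u)}\,du.
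\]
By ($\Theta$2), this function lies in $\Theta_b\nu^{-w_0}$. Let $[\GL_b]^1$ be the part of $[\GL_b]$ where $\nu=1$.

\begin{theorem}\label{residue}
The function $Z(w;\theta,\Phi)$ extends meromorphically to $\re w>w_0-\frac1n$, with at most a simple pole at $w_0$. There is a constant $c_0>0$, depending only on the measures, such that
\[
\operatorname*{Res}_{w=w_0}Z(w;\theta,\Phi)=c_0\int_{[\GL_b]^1}\theta(h)\,\overline{E^0_\Phi(h)}\,dh.
\]
\end{theorem}

Poles of such integrals appear in \cite[\S1]{FG1} as an obstruction to the existence of cuspidal theta representations. Here neither form is cuspidal. We regularize with a Hecke operator, in the spirit of Kudla and Rallis \cite{KR}.

\subsection{Two Fourier coefficients}
For $0\le i\le a-1$, let $Y_i$ be the unipotent group generated by $N_a$ and by the root subgroups in positions $(b+j,c)$ and $(c,b+j')$, where $c\le b$, $j\le i$ and $j'\ge i+2$. Extend $\psi$ from $N_a$ to $Y_i$ trivially on these root subgroups. Put
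\[
V_i(\Phi)=\int_{[Y_i]}\Phi(y)\,\overline{\psi(y)}\,dy.
\]
The groups $Y_0$ and $\omega_aY_{a-1}\omega_a^{-1}$ are the standard unipotent radicals of types $(b+1,1^{a-1})$ and $(1^{a-1},b+1)$. Let
\[
E_\Phi(h)=|\det h|^{a/2-1}\,V_{a-1}(h\Phi),\qquad h\in G_b(\A).
\]
The following exchange of roots is the one used in \cite{JPSS,Co}.

\begin{lemma}\label{exchange}
There is $\Phi^*\in\Theta_n$ such that, for all $h\in G_b(\A)$,
\[
E_\Phi(h)=|\det h|^{-a/2}V_0(h\Phi^*),\qquad
\KK(\Phi)(h)=|\det h|^{-a/2}W_{\Phi^*}(h).
\]
\end{lemma}

\begin{proof}
Let $1\le i\le a-1$. Write $r(y)$ for the unipotent element with $y\in\A^b$ in row $b+i$, and $c(x)$ for the one with $x\in\A^b$ in column $b+i+1$. Both normalize $Y_{i-1}\cap Y_i$ and preserve its character, and $\psi([r(y),c(x)])=\psi(yx)$. Expand the coefficient of $\Phi$ along $Y_{i-1}\cap Y_i$ in a Fourier series in $x$. The terms are $V_{i-1}(r(y)\Phi)$ with $y\in F^b$. Integrating over $r(F^b\backslash\A^b)$, we get
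\[
V_i(h\Phi)=\int_{\A^b}V_{i-1}(r(y)h\Phi)\,dy
=|\det h|^{-1}\int_{\A^b}V_{i-1}(h\,r(y)\Phi)\,dy.
\]
By the Dixmier--Malliavin theorem, $\Phi$ is a finite sum of vectors $\int\phi(x)c(x)\Phi_1\,dx$ with $\phi\in C_c^\infty(\A^b)$. For such a vector, the last integral equals $V_{i-1}(h\Phi')$, where
\[
\Phi'=\int_{\A^b}\hat\phi(y)\,r(y)\Phi_1\,dy.
\]
This uses only that $V_{i-1}$ is $(Y_{i-1},\psi)$-equivariant. The integral of $W_\Phi(\bar u(y))$ over the first $i-1$ rows of $y$ has the same equivariance. So the same $\Phi'$ removes row $i$ from the integral \eqref{kernel}. Now descend from $i=a-1$ to $i=1$.
\end{proof}

\subsection{Removing the degenerate terms}
Choose $v\notin S$ such that $\theta$, $\Phi$ and $\Phi^*$ are spherical at $v$, and put $q=q_v$. Let $T$ be the spherical Hecke operator of $G_b(F_v)$ with Satake transform $\prod_{i=1}^b(z_i-q^{(n-1)/2})$. It acts on the spherical vectors of $\Theta_b\nu^{-w}$ by
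\[
P(w)=\prod_{i=1}^b\bigl(q^{nw+(b+1)/2-i}-q^{(n-1)/2}\bigr).
\]
At $w=w_0$ the first exponent in each factor is $\frac{n+1}2+b-i$. Hence $P(w_0)\ne0$.

There are $\Phi_1,\Phi_2\in\Theta_n$, obtained from $\Phi$ and $\Phi^*$ by twists of $T$, such that
\begin{equation}\label{two}
TE_\Phi(h)=E_{\Phi_1}(h)=|\det h|^{-a/2}V_0(h\Phi_2).
\end{equation}
They also satisfy $T\KK(\Phi)=\nu^{-a/2}W_{\Phi_2}$ and $E^0_{\Phi_1}=TE_\Phi^0=P(w_0)E_\Phi^0$.

\begin{lemma}\label{cusp}
For $h\in G_b(\A)$,
\[
V_0(h\Phi_2)=\sum_{\gamma\in N_b(F)\backslash\GL_b(F)}W_{\Phi_2}(\gamma h).
\]
Moreover, for $1\le j\le b$, the constant term along $U_{j,b+1-j}$ of the function $x\mapsto V_0(\diag(x,1_{a-1})\Phi_2)$ on $G_{b+1}(\A)$ vanishes on $G_b(\A)$.
\end{lemma}

\begin{proof}
For $0\le j\le b$, let $D_j$ be the functional on $\Theta_n$ which takes the constant term along $U_{j,n-j}$ and then the Whittaker coefficient on the block $G_{n-j}$. Thus $D_0$ is the Whittaker coefficient. The column-by-column Fourier expansion of Piatetski-Shapiro and Shalika expresses $V_0(h\Phi_2)$ through the values $D_{j'}(\gamma h\Phi_2)$, with $\gamma\in\GL_b(F)$ and $0\le j'\le b$. The terms with $j'=0$ form the sum in the lemma. The expansion of the constant term along $U_{j,b+1-j}$ involves only $j'\ge j$. So it suffices to show that $T$ kills
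\[
f(h)=|\det h|^{-a/2}D_j(h\Phi^*)\qquad(1\le j\le b).
\]

This function is left invariant under $U_{j,b-j}(\A)$. By ($\Theta$2), for each $h$ the function $g\mapsto|\det g|^{-(b-j)/2}f(\diag(g,1)h)$ on $G_j(\A)$ lies in $\Theta_j\nu^{-(n-j)/2n}$. This representation has $q^{(n-1)/2}$ among its Satake parameters at $v$. By the Iwasawa decomposition, $T$ acts on $f$ through its normalized constant term on $G_j\times G_{b-j}$. That constant term has the factor $\prod_{i\le j}(z_i-q^{(n-1)/2})$. Hence $Tf=0$.
\end{proof}

We unfold the sum in Lemma \ref{cusp} and move $T$ to the other factor. For $\re w\gg0$ this gives
\begin{equation}\label{unfolded}
P(w)\,Z(w;\theta,\Phi)=\int_{[\GL_b]}\theta(h)\,\overline{E_{\Phi_1}(h)}\,|\det h|^w\,dh.
\end{equation}

\subsection{Estimates on a Siegel set}
A Siegel set of $G_b(\A)$ is contained in a set of elements $t\kappa$, where $\kappa$ lies in a compact set and $t=\diag(t_1,\dots,t_b)$ with real $t_1\ge\dots\ge t_b>0$. Write
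\[
t=\prod_{j=1}^b\diag(1_{b-j},y_j1_j),
\]
so that $y_b=t_1$, and $y_j\le1$ for $j<b$. Put
\[
\epsilon_j=-\tfrac12j(n-j)(1-\tfrac1n),\qquad
\Lambda(t)=\prod_{j<b}y_j^{\,\epsilon_j+j(a/2-1)}.
\]

We recall a standard estimate, proved by integration by parts \cite[I.2.10]{MW}. Let $f$ be a smooth function of uniform moderate growth on $N_r(F)\backslash G_r(\A)$, and let $U=U_{j,r-j}$. There is $C$ such that, for every $M$,
\begin{equation}\label{decay}
|(f-f_U)(t\kappa)|\ll_M\bigl(\min_\alpha\alpha(t)\bigr)^{-M}\|t\|^C.
\end{equation}
Here $t\in\R_{>0}^r$, the element $\kappa$ lies in a compact set, and $\alpha$ runs over the roots in $U$.

\begin{lemma}\label{bounds}
For all $M$ and all $\varepsilon>0$, the following hold on a Siegel set:
\begin{align*}
|(E_{\Phi_1}-E^0_{\Phi_1})(t\kappa)|&\ll t_1^M\Lambda(t)&&(t_1\le1),\\
|E_{\Phi_1}(t\kappa)|&\ll t_1^{-M}\Lambda(t)\prod_{j<b}y_j^{-\varepsilon}&&(t_1\ge1),\\
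|E^0_{\Phi_1}(t\kappa)|&\ll t_1^{-bw_0}\Lambda(t),\\
|\theta(t\kappa)|&\ll\prod_{j<b}y_j^{-\frac12j(b-j)(1-\frac1n)}.
\end{align*}
\end{lemma}

\begin{proof}
For $x\in G_{b+1}(\A)$ put $f(x)=V_{a-1}(\omega_a^{-1}\diag(1_{a-1},x)\omega_a\Phi_1)$. This function is left invariant under $N_{b+1}(F)$. Let $c_j$, for $1\le j\le b$, be the operation of taking the constant term along $U_{b+1-j,j}$. The $c_j$ are commuting projections. The values of $f$ and $c_bf$ at $\diag(1,h)$, multiplied by $|\det h|^{a/2-1}$, are $E_{\Phi_1}(h)$ and $E^0_{\Phi_1}(h)$. By ($\Theta$2), left translation by $\diag(1,y1_j)$ multiplies $c_jf$ by $y^{\epsilon_j}$.

For $I\subset\{1,\dots,b\}$ let
\[
f_I=\prod_{j\in I}c_j\prod_{j\notin I}(1-c_j)\,f,
\]
so that $f=\sum_If_I$. Let $t^I$ be obtained from $t$ by setting $y_j=1$ for $j\in I$. Then
\[
f_I(\diag(1,t\kappa))=\prod_{j\in I}y_j^{\epsilon_j}\cdot f_I(\diag(1,t^I\kappa)).
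\]
We estimate the last factor by \eqref{decay}, using the index $j\notin I$ for which $y_j$ is smallest, if there is one. If $b\in I$, this factor is bounded. If $b\notin I$, it is $O(t_1^M)$ for $t_1\le1$, and it is $O(t_1^{C'})$ for $t_1\ge1$, with some $C'$.

Since $\epsilon_j\le0$, the first and third estimates follow. So does the bound
\begin{equation}\label{poly}
|E_{\Phi_1}(t\kappa)|\ll t_1^{C''}\Lambda(t)\qquad(t_1\ge1).
\end{equation}
The same argument applied to $\theta$ gives the fourth estimate.

Finally, let $t_1>1$ and put $t_{b+1}=1$. There is $j\le b$ with $t_j/\max(t_{j+1},1)\ge t_1^{1/b}$. By \eqref{two}, Lemma \ref{cusp} and \eqref{decay},
\[
|E_{\Phi_1}(t\kappa)|\ll_Mt_1^{-M}\prod_{j<b}y_j^{-C},
\]
with $C$ independent of $M$. A weighted geometric mean of this bound and \eqref{poly} gives the second estimate.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{residue}}
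The Haar measure on the Siegel set contributes $\delta_b^{-1}(t)=\prod_jy_j^{j(b-j)}$. Multiply this by $\Lambda(t)$, by $|\det t|^w$ and by the bound for $\theta$. For $j<b$, the resulting exponent of $y_j$ is
\[
j\Bigl(w-w_0+\frac{b-j}n\Bigr).
\]
Its real part is positive for $\re w>w_0-\frac1n$.

Choose a fundamental domain $\R_{>0}\times\mathcal F$ in the Siegel set, with $\nu=1$ on $\mathcal F$. Split \eqref{unfolded} into the integrals of $\overline{E_{\Phi_1}}$ over $t_1\ge1$, of $\overline{E_{\Phi_1}-E^0_{\Phi_1}}$ over $t_1\le1$, and of $\overline{E^0_{\Phi_1}}$ over $t_1\le1$. By Lemma \ref{bounds}, the first two are holomorphic for $\re w>w_0-\frac1n$. In the third we integrate over $\R_{>0}$, and obtain
\[
\frac{c_0}{w-w_0}\int_{\mathcal F}\theta(h)\,\overline{E^0_{\Phi_1}(h)}\;t_1(h)^{-b(w-w_0)}\,dh.
\]
The integral here is holomorphic in the same half-plane. Since $E^0_{\Phi_1}=P(w_0)E_\Phi^0$, and $P(w_0)$ is real and non-zero, the theorem follows on dividing by $P(w)$. \qed

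\begin{corollary}\label{generic}
The Whittaker coefficient does not vanish on $\Theta_n$.
\end{corollary}

\begin{proof}
Take $a=1$. By ($\Theta$2) we can choose $\Phi$ with $E^0_\Phi\ne0$. For $\theta=\nu^{w_0}E_\Phi^0$, the residue in Theorem \ref{residue} is not zero.
\end{proof}

\section{Part B of Theorem \ref{main}}\label{partB}

\subsection{Unfolding along the open orbit}
In this subsection we again fix $v\notin S$. For each $m$, let $\Omega_m$ be the genuine function on $G_m$ which is $(N_m,\psi)$-equivariant on the left, $K$-invariant on the right, and satisfies
\[
\Omega_m(\varpi^\mu)=\delta_m^{1/2}(\varpi^\mu)\,W_n^\natural(\mu)
\]
for partitions $\mu$ with at most $m$ parts. We set it equal to zero on all other double cosets. It has the following properties.
\begin{enumerate}
\item[(i)] If $\Omega_m(x)\ne0$, then for each $j$ the maximal minors of the last $j$ rows of $x$ are integral.
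\item[(ii)] $\Omega_m(\diag(x,1))=|\det x|^{1/2}\Omega_{m-1}(x)$.
\item[(iii)] $\Omega_n(x)=W_n(x)$ if the last row of $x$ is integral.
\item[(iv)] For $m>n$, $x\in G_n$ and $g\in G_{m-n}$, we have $\Omega_m(\diag(x,g))=0$ unless $g\in\mu_{2n}N_{m-n}K$.
\end{enumerate}

Let $m=b+k$, with $G_b$ the upper left and $G_k$ the lower right block of $G_m$. For a partition $\mu$ with at most $k$ parts, put $t=\varpi^\mu\in G_k$ and
\[
\KK_\mu(h)=\delta_k^{-1/2}(t)\,|\det t|^{-b/2}|\det h|^{-k/2}\int_{M_{k\times b}}\Omega_m(h\bar u(y)t)\,dy.
\]
The matrix of $h\bar u(y)t$ is $\left(\begin{smallmatrix}h&0\\y&t\end{smallmatrix}\right)$. So by (i), the integral is over a compact set.

If $\mu_k=0$, the last row of $y$ must be integral and can be absorbed into $K$. Together with (ii), this shows that $\KK_\mu$ does not depend on $k$. For a spherical Whittaker function $W''$ of $\Theta_b$, put
\[
\Psi(w;W'',\mu)=\int_{N_b\backslash\GL_b}W''(h)\,\overline{\KK_\mu(h)}\,|\det h|^w\,dh.
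\]

\begin{proposition}\label{open}
Let $W$ be a spherical Whittaker function of an irreducible genuine unramified representation $\pi$ of $G_k$. For $\re s$ and $\re w$ large,
\begin{multline*}
\sum_\mu W^\natural(\mu)\,\Psi(w;W'',\mu)\,q^{-(s+w)|\mu|}\\
=L(nw-\tfrac{n-1}2,\Theta_b)\,L(n(s+w)-\tfrac{n-1}2,\pi)\,J(s;W,W'').
\end{multline*}
\end{proposition}

\begin{proof}
The function
\[
W_s(x)=\int_{U_{b,k}}f_s(\omega_kux)\,\overline{\psi(u)}\,du
\]
is a spherical Whittaker function of the representation induced from $\pi\nu^s\otimes\Theta_b$, and $W_s(1)=J(s;W,W'')$. By Proposition \ref{euler}, the right side of the asserted identity is
\begin{align*}
R(w;W_s,W_n)&=\int_{N_m\backslash\GL_m}W_s(x)\,\overline{\Omega_m(x)}\,|\det x|^w\,dx\\
&=\int_{(N_b\times N_k)\backslash\GL_m}f_s(\omega_kx)\,\overline{\Omega_m(x)}\,|\det x|^w\,dx.
\end{align*}
The last integral converges absolutely. Indeed, on the dominant cones, $W$, $W''$ and $W_n$ are bounded by positive characters. So $|f_s|$ is bounded by a spherical vector in a principal series of $\GL_m$. The Gindikin--Karpelevich formula then bounds the integral over $U_{b,k}$ for $\re s\gg0$, and the remaining sum over partitions converges for $\re w\gg0$.

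Write $x=hg\bar u(y)\kappa$ with $h\in G_b$, $g\in G_k$ and $\kappa\in K$. Then $dx=dh\,dg\,dy\,d\kappa$, and
\[
f_s(\omega_kx)=|\det g|^{s+b/2}|\det h|^{-k/2}W(g)W''(h).
\]
We have $g\bar u(y)=\bar u(gy)g$, and the change of variable in $y$ contributes $|\det g|^{-b}$. The integral over $g$ is a sum over dominant $\varpi^\mu$ with weight $\delta_k^{-1}(\varpi^\mu)$. By (i), only partitions contribute. This gives the left side.
\end{proof}

We now compare $\KK_\mu$ with the kernel of Section \ref{pole}. Let $\Phi^0$ be the spherical vector of the local representation $\Theta_n$. For any $\Phi$ in that representation, define $\KK(\Phi)$ by the local analogue of \eqref{kernel}, using the Whittaker functional which gives $W_n$. Write $\bar u_a(y)$ for $\bar u$ of the $a\times b$ matrix whose last row is $y$ and whose other rows are zero. For $t\in G_a$ and a column vector $\eta$ of length $b$, put
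\[
\Phi_{t,\eta}=\int_{\OO^b}\psi(y\eta)\,\bar u_a(y)\,t\,\Phi^0\,dy.
\]

\begin{lemma}\label{compare}
\begin{enumerate}
\item If $\mu$ has at most $a$ parts and $t=\varpi^\mu\in G_a$, then
\[
\KK_\mu=\delta_a^{-1/2}(t)\,|\det t|^{-b/2}\,\KK(\Phi_{t,0}).
\]
\item If $\mu$ has more than $a$ parts, then $\KK_\mu$ is a finite linear combination of functions $h\mapsto\KK(\Phi_{t',\eta})(hh_1)$, with $h_1\in G_b$, $t'\in G_a$ and $\eta\notin\OO^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $k=a$ and use (i) and (iii).

For (2), let $k>a$. Write $t=t't''$, where $t'$ consists of the first $a$ entries. Split the variable of integration into its first $a$ rows $y$ and its remaining rows $y''$. The element $\bar u(y'')t''$ lies in the block on the indices $\{1,\dots,b\}\cup\{n+1,\dots,m\}$, and this block commutes with $t'$. Its Iwasawa decomposition in this block is
\[
\bar u(y'')t''=u(X)\,h_1g_1\kappa,
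\]
where $u(X)$ is upper unipotent with $X\in M_{b\times(m-n)}$, $h_1\in G_b$ and $g_1\in G_{m-n}$. We can take $X,h_1,g_1$ locally constant in $y''$. As $y''$ lies in a compact set, only finitely many values occur. By (iv), we may assume that $g_1\in N_{m-n}$.

Conjugating $u(X)$ by $h\bar u(y)$ gives an element of $U_{n,m-n}$. Its $(n,n+1)$ entry is $y_aXe_1$, where $y_a$ is the last row of $y$. Therefore the integrand equals
\[
\psi(g_1)\,\psi(y_aXe_1)\,|\det(hh_1t')|^{(k-a)/2}\;\Omega_n\bigl(hh_1\bar u(yh_1)t'\bigr).
\]
Replace $y$ by $yh_1^{-1}$ and integrate over $y$. By (i) and (iii), the contribution to $\KK_\mu(h)$ is a constant multiple of $\KK(\Phi_{t',\eta})(hh_1)$, with $\eta=h_1^{-1}Xe_1$.

Finally, column $n+1$ of $\kappa=g_1^{-1}h_1^{-1}u(-X)\bar u(y'')t''$ is $\varpi^{\mu_{a+1}}(e_{n+1}-\eta)$. This vector is primitive, and $\mu_{a+1}>0$. Hence $\eta\notin\OO^b$.
\end{proof}

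\subsection{Taking the residue}
We return to the global setting. For a family of partitions $\mu$ and for $W''\in\WW_b$, define $\Psi(w;W'',\mu)$ by the integral over $\A^S$ with kernel $\prod_{v\notin S}\KK_{\mu_v}$.

Proposition \ref{open} holds over any finite set of places, because there $W$ and $W''$ are finite sums of products. Letting the set grow, we obtain
\begin{multline}\label{global}
L^S(n(s+w)-\tfrac{n-1}2,\pi)^{-1}\sum_\mu W^\natural(\mu)\,\Psi(w;W'',\mu)\,\Nm\dd(\mu)^{-s-w}\\
=L^S(nw-\tfrac{n-1}2,\Theta_b)\,J(s;W,W'').
\end{multline}
This is an identity of formal Dirichlet series in $s$. For each ideal, the equality of coefficients holds for $\re w\gg0$.

Fix $\theta\in\Theta_b^{K^S}$ and $\Phi\in\Theta_n^{K^S}$. By ($\Theta$2), the function
\begin{equation}\label{thetaprime}
\theta'(g)=|\det g|^{-\frac b2(1-\frac1n)}\int_{[\GL_b]^1}\Phi_{U_{a,b}}(\diag(g,h)\,\omega_a)\,\overline{\theta(h)}\,dh
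\end{equation}
lies in $\Theta_a^{K^S}$. Let $W'\in\WW_a$ be its Whittaker coefficient.

By local uniqueness, $W_\Phi(x)=W_\Phi(x_S)\prod_{v\notin S}W_{n,v}(x_v)$. Let $\KK_S$ be the factor of $\KK(\Phi)$ at $S$. For $\re w\gg0$, define a function on $G_b(\A^S)$ by
\[
W''_w(h)=\int_{N_b(F_S)\backslash\GL_b(F_S)}W_\theta(h_Sh)\,\overline{\KK_S(h_S)}\,|\det h_S|^w\,dh_S.
\]
For each $h_S$, the function $h\mapsto W_\theta(h_Sh)$ lies in the finite dimensional space $\WW_b$. Hence $W''_w\in\WW_b$. This is all that we need to know about the places in $S$.

\begin{lemma}\label{respsi}
For each $\mu$, the function $w\mapsto\Psi(w;W''_w,\mu)$ extends meromorphically to $\re w>w_0-\frac1n$. It has at most a simple pole at $w_0$, with residue
\[
c_0\,\overline{W'^\natural(\mu)}\;\Nm\dd(\mu)^{b/2n}.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{compare} at each $v$ where $\mu_v$ is not empty. This writes the function as a finite linear combination of terms
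\[
|\det h_1|^{-w}Z(w;h_1^{-1}\theta,\Phi'),
\]
where $\Phi'$ is obtained from $\Phi$ by replacing $\Phi^0_v$ with vectors $\Phi_{t,\eta}$ at those places. Theorem \ref{residue} applies to each term.

Conjugation by $\omega_a$ takes $\bar u(M_{a\times b})$ to $U_{a,b}$. So $E^0_{\bar u(y)\Phi'}=E^0_{\Phi'}$ for all $y\in M_{a\times b}(\A)$ and all $\Phi'$.

Suppose that some $\mu_v$ has more than $a$ parts. Then the residue of each term has the factor $\int_{\OO_v^b}\psi(y\eta)\,dy$, which is zero. This agrees with $W'^\natural(\mu)=0$.

Otherwise put $t=\varpi^\mu\in G_a(\A^S)$. The residue is
\[
c_0\,\delta_a^{-1/2}(t)\,|\det t|^{-b/2}\int_{[\GL_b]^1}\theta\,\overline{E^0_{t\Phi}}
=c_0\,\delta_a^{-1/2}(t)\,|\det t|^{-b/2n}\,\overline{W'(t)}.\qedhere
\]
\end{proof}

\subsection{Completion of the proof of Part B}
Let $\mathcal D$ be the vector space of all families of formal Dirichlet series indexed by the triples $(k,\pi,W)$. It is a product of copies of $\C$. Define a linear map $\mathbf J:\WW_b\to\mathcal D$ and a conjugate-linear map $\mathbf R:\WW_a\to\mathcal D$ by
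\begin{align*}
\mathbf J(W'')&=\bigl(J(s;W,W'')\bigr)_{k,\pi,W},\\
\mathbf R(W')&=\bigl(L^S(ns+\tfrac{b+1}2,\pi)^{-1}R(s+\tfrac12;W,W')\bigr)_{k,\pi,W}.
\end{align*}
We must show that both maps are injective and that they have the same image.

\emph{The map $\mathbf R$ is injective.} Suppose that $\mathbf R(W')=0$, and take $k=a$ and $W=W'$. The coefficients of $R(s;W',W')$ are sums of terms $|W'^\natural(\mu)|^2$. So $W'^\natural(\mu)=0$ for all $\mu$. Every dominant $\varpi^\mu$ becomes integral after multiplication by a central element. Hence $W'=0$.

\emph{The image of $\mathbf R$ lies in the image of $\mathbf J$.} Let $W'$ come from $\theta$ and $\Phi$ by \eqref{thetaprime}. Let $c(w)$ be the family of left sides of \eqref{global}, with $W''=W''_w$. Each coordinate of $c(w)$ is a finite combination of the functions in Lemma \ref{respsi}, with entire coefficients. We have
\[
nw_0-\tfrac{n-1}2=\tfrac{b+1}2,\qquad w_0-\tfrac b{2n}=\tfrac12.
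\]
So, coordinate by coordinate,
\[
\operatorname*{Res}_{w=w_0}c(w)=c_0\,\mathbf R(W').
\]

The subspace $\mathbf J(\WW_b)$ is finite dimensional. It is therefore the common kernel of a set of linear forms on $\mathcal D$, each of which involves only finitely many coordinates. By \eqref{global}, any such form kills $c(w)$ for $\re w\gg0$. By analytic continuation it kills the residue. Thus $\mathbf R(W')\in\mathbf J(\WW_b)$.

It remains to see that these $W'$ span $\WW_a$. The forms \eqref{thetaprime} span a $G_a(F_S)$-stable subspace of $\Theta_a^{K^S}$. By irreducibility of $\Theta_n$ and the Iwasawa decomposition, there is $\Phi\in\Theta_n^{K^S}$ for which $\Phi_{U_{a,b}}(\diag(g,h)\omega_a)$ is not identically zero. By ($\Theta$2), some $\theta$ then gives $\theta'\ne0$. So the subspace is non-zero, and hence dense. Its image in the finite dimensional space $\WW_a$ is the whole space.

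\emph{Counting dimensions.} We have shown that
\[
\dim\WW_a\le\dim\mathbf J(\WW_b)\le\dim\WW_b.
\]
The same argument with $a$ and $b$ interchanged gives $\dim\WW_b\le\dim\WW_a$. So all three dimensions are equal. Hence $\mathbf J$ is injective and has the same image as $\mathbf R$. The required bijection is $\mathbf R^{-1}\circ\mathbf J$, and it is unique because $\mathbf R$ is injective. \qed

\section{Part C of Theorem \ref{main}}

Take $k=1$, and choose $W$ with $W(d)\ne0$. Compare the coefficients of the ideal $\dd$ in Part (B). The factor $L^S$ is supported on $n$-th powers, so it does not contribute. The coefficient on the left is
\[
\Nm\dd^{-1/2}\,W(d)\,\overline{(\delta_a^{-1/2}W')(\diag(d,1_{a-1}))}.
\]

We compute the right side one place $v\mid\dd$ at a time. The integral there is over column vectors $u\in\mathfrak p^{-1}\OO^b\smallsetminus\OO^b$. The function $f_s(\omega_1u)$ is unchanged if $u$ is translated by $\OO^b$ or multiplied by $N_b(\OO)$. So we can replace $u$ by $u_je_j$, where $j$ is the last index with $u_j\notin\OO$. The $G_b$-component of $\omega_1u$ is then diagonal, with valuation vector $-e_j$. This is dominant only for $j=b$.

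For $j=b$, the other coordinates of $u$ contribute the volume $q^{b-1}$. Write $u_b=c\varpi^{-1}$ with $c$ a unit. As in the proof of Lemma \ref{swap},
\[
f_s(\omega_1u)=\zeta\,\eta(c)\,f_s(\diag(\varpi,1_{b-1},\varpi^{-1})),
\]
where $\eta$ has order $n$ and $\zeta\in\mu_{2n}$. Neither depends on $W$ or $W''$. The sum over $c$ against $\overline{\psi(c\varpi^{-1})}$ is a Gauss sum $\mathfrak g$. The value of $\delta_{b+1}^{1/2}$ at $\diag(\varpi,1_{b-1},\varpi^{-1})$ is $q^{-b}$.

So the place $v$ contributes $q^{-1/2}g_v$, with $g_v=\zeta q^{-1/2}\mathfrak g$. The coefficient on the right is therefore
\[
\Nm\dd^{-1/2}\,g(d)\,W(d)\,(\delta_b^{-1/2}W'')(\diag(1_{b-1},d^{-1})).
\]
This proves Part (C). \qed

\section{A remark on the choice of the cover}\label{remark}

The $n$-fold cover of $\SL_r$ has several extensions to $\GL_r$. The cocycle of $G_r$ differs from those of Kazhdan and Patterson by a power of the Hilbert symbol $(\det g,\det g')_{2n}$. All these covers therefore agree on the subgroup where the determinant is a $2n$-th power. Conjecture \ref{conj} involves four different ranks, so one has to choose the extensions compatibly. We chose $G_r$ because its blocks commute, so that $\pi\otimes\Theta_b$ is an ordinary tensor product.

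This choice is the reason for the hypothesis $\mu_{2n}\subset F$. If the blocks commute, the commutator of the cover of $\GL_1$ must be the Hilbert symbol of order $n$. This symbol is alternating at every place only when $-1$ is an $n$-th power in $F$. For even $n$, a field which contains $\mu_n$ but not $\mu_{2n}$ would require the metaplectic tensor product, and we have not treated that case.

\end{document}
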